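# Deterministic Round Compression: Maximal Matching in $O(\log\log n+\sqrt{\log(n/S)})$ MPC Rounds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work in the massively parallel computation (MPC) model. The input is a graph with vertex set $\{1,\dots,n\}$ and $m$ edges. Each machine stores, sends and receives $O(S)$ words per round, where $n^\delta\le S\le n$ for a fixed $\delta>0$. Constants may depend on $\delta$, and logarithms are binary.

Czumaj, Łącki, Mądry, Mitrović, Onak and Sankowski [1] find an $O(1)$-approximate maximum matching, with constant probability, in $O((\log\log n)^2+\log(n/S))$ rounds. To our knowledge, the best later results for general graphs are the following.

* **Randomized, near-linear memory.** Assadi et al. [2] and Ghaffari et al. [3] reduced the number of rounds to $O(\log\log n)$. Behnezhad, Hajiaghayi and Harris [4] find a maximal matching in $O(\log\log\Delta)$ rounds, where $\Delta$ is the maximum degree. With total memory $O(m+n^{1+\beta})$ for any fixed $\beta>0$, they also obtain $O(\log\log n)$ rounds for some $S=n/2^{\Omega(\sqrt{\log n})}$.
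* **Randomized, $S=n^\delta$.** Ghaffari and Uitto [5] find maximal and approximately maximum matchings in $O(\sqrt{\log\Delta}\,\log\log\Delta+\sqrt{\log\log n})$ rounds. Onak [6] obtained $\tilde O(\sqrt{\log n})$ rounds for approximate matching. Recent work [7] still lists [5] as the best known.
* **Deterministic.** Czumaj, Davies and Parter [8] need $O(\log\Delta+\log\log n)$ rounds, and $O(\log\Delta)$ rounds in the congested clique. Fischer, Giliberti and Grunau [9] replace $\Delta$ by the arboricity in the first bound. In the worst case these bounds are $\Theta(\log n)$, even for $S=n$.

We take the square root of both terms in the bound of [1], make the matching maximal, and remove the randomness.

**Theorem 1.** Let $\ell=\log(4n/S)$. There are deterministic MPC algorithms, with total memory $O(m+n)$ and polynomial local computation, that find:

**(a)** a maximal matching in $O(\log\log n+\sqrt{\ell})$ rounds;

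**(b)** a $(2+\varepsilon)$-approximate maximum matching and minimum vertex cover in $O\big((\log\log n+\sqrt{\ell/\log\ell}\,)\log(1/\varepsilon)\big)$ rounds, for any $\varepsilon\in(0,1/2)$.

With total memory $O((m+n)n^\beta)$ for a fixed $\beta>0$, the terms $\sqrt\ell$ and $\sqrt{\ell/\log \ell}$ improve to $\ell/\sqrt{\log n}$ and $\ell/\sqrt{\log n\log\log n}$.

The worst-case round bounds compare as follows.

| Setting | Previous randomized | Previous deterministic | This paper (deterministic) |
|---|---|---|---|
| $S=n$, maximal or approximate | $O(\log\log n)$ | $O(\log n)$ | $O(\log\log n)$ |
| $S=n^\delta$, maximal | $O(\sqrt{\log n}\,\log\log n)$ | $O(\log n)$ | $O(\sqrt{\log n})$ |
| $S=n^\delta$, approximate | $O(\sqrt{\log n}\,\log\log n)$ | $O(\log n)$ | $O(\sqrt{\log n/\log\log n})$ |

For $S=n^\delta$ we improve even on the randomized bounds. For $S=n$ we improve the deterministic bound exponentially, and we match but do not beat the randomized one.

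Two consequences follow from known reductions.

* Lenzen's deterministic routing [10] simulates an MPC round with $O(n)$ machines of memory $O(n)$ in $O(1)$ congested-clique rounds. So maximal matching has a deterministic $O(\log\log n)$-round congested-clique algorithm.
* Fischer, Mitrović and Uitto [11, Theorem 1.2] reduce $(1+\varepsilon)$-approximate matching to $\mathrm{poly}(1/\varepsilon)$ calls to an $O(1)$-approximation and to a routine that processes components of size $\mathrm{poly}(1/\varepsilon)$. So for fixed $\varepsilon$, the matching in (b) can be made $(1+\varepsilon)$-approximate.

### Approach and credit

We define a deterministic fractional matching process that is stable in a weighted $\ell_1$ norm. Running it on a sample gives almost the same answer as running it on the whole graph, provided the sample estimates a few *fixed* sums well in mean square. This needs so little randomness that we can enumerate every seed. We then round the fractional solution almost without loss, again with a short seed.

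We build on several earlier ideas:

* vertex partitioning [1], and comparing samples with a global solution [2, 3];
* graph exponentiation [12] on sampled graphs [5, 6], and its pipelining, used for sparse graphs in [13];
* conditional expectations, and shortening seeds by coloring [14, 8, 9];
* reinvesting freed memory [15].

Process I below is a fractional form of the Israeli–Itai and Luby algorithms [16]. Process II attains the convergence rate of [17]. Lemma 7 is a form of the Rödl nibble.

## 2. Preliminaries

We assume $n$ is sufficiently large. We use an integer parameter $t\ge\log\log\log n$ and put
$$B=2^t,\qquad A=B^{150},\qquad D=A^8 .$$

Edge weights are nonnegative. For weights $x$, the *load* of $v$ is $x(v)=\sum_u x_{uv}$, and $|x|=\sum_e x_e$. A *fractional matching* has all loads at most 1. For a graph $F$, $|F|$ is its number of edges.

The *radius-$R$ ball* of $v$ consists of the edges on paths of length at most $R$ from $v$. An algorithm has *locality $R$* if the output at each vertex depends only on its radius-$R$ ball and a shared seed.

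### Standard tools

**Sorting.** Sorting and prefix sums take $O(1)$ deterministic rounds and linear total memory [18]. Hence so do lookups, copying, and aggregation by key.

**Conditional expectations.** Suppose an objective depends on an $O(\log n)$-bit seed and is a sum of terms, each computable from the seed and $O(\sqrt S)$ words. Then in $O(1)$ rounds we can find a seed at least as good as the average. To do so, fix $\lfloor\frac12\log S\rfloor$ bits at a time. Each machine evaluates its conditional expectations by enumeration, and these are added in a tree of fan-in $\sqrt S$.

**Short names.** One step of Linial's algorithm [19] has locality 1. It turns a proper $K$-coloring of a graph of maximum degree $d$ into one with $O(d^2\log^2K)$ colors. Apply it twice to the square of a graph of maximum degree $B^{O(1)}$. Since $B\ge\log\log n$, this assigns, with locality 4, *names* from a set of size $B^{O(1)}$ such that vertices within distance two have different names.

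**Expanders.** For every integer $z$ there is an explicit 8-regular multigraph on $\mathbb Z_z^2$, given by affine permutations, whose nontrivial eigenvalues have absolute value at most $5\sqrt2$ (Margulis; Gabber and Galil; see [20, Section 8]).

**Vizing's theorem.** A multigraph with maximum degree $d$ and maximum multiplicity $k$ can be properly edge-colored with $d+k$ colors in polynomial time and linear space.

### Elementary facts

**(F1)** Mark edges with probabilities $\pi_e$, where all $\pi(v)\le1/4$, so that any two adjacent edges are marked independently. By a union bound, $e$ is an isolated marked edge with probability at least $\pi_e/2$.

**(F2)** If $Y\ge0$ and $\mathbb EY\le h/2$, then $\mathbb E[Y\mathbf 1_{Y>h}]\le4\operatorname{Var}(Y)/h$. Indeed, $Y>h$ implies $(Y-\mathbb EY)^2\ge Yh/4$.

**(F3)** If $\mathbb EY=\mu\le1$ and $\operatorname{Var}Y\le\mu/q$ with $q\geq1$, then $\mathbb E(Y-1)_+\le2\mu/\sqrt q$. For $\mu\ge1/2$, use $\mathbb E|Y-\mu|\le\sqrt{\mu/q}$. For $\mu<1/2$, use $(Y-1)_+\le(Y-\mu)^2/2$.

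**(F4)** Let $\operatorname{trim}(y)_{uv}=y_{uv}/\max(1,y(u),y(v))$. This is a fractional matching, and $|y|-|\operatorname{trim}(y)|\le\sum_v(y(v)-1)_+$.

**(F5)** Let $g$ assign the vertices to $q$ parts by a uniform 3-wise independent hash of their names. Put $x^g_{uv}=q\,x_{uv}\mathbf 1[g(u)=g(v)]$. For fixed $v$, these indicators are pairwise independent with mean $1/q$. So $\mathbb Ex^g=x$, and for numbers $f_u\in[0,1]$,
$$\operatorname{Var}\Big(\sum_u x^g_{uv}f_u\Big)\le q\|x\|_\infty\,x(v).$$

### Two constant-round routines

Both routines use linear total memory.

**Lemma 2 (edge coloring).** Suppose we are given graphs $F_i$ with degree bounds $\Delta_i\le n^3$ that are powers of two, and a number $\eta\in[n^{-O(1)},1/2]$. In $O(1)$ rounds we can discard at most an $\eta$ fraction of all their edges and properly color the rest of each $F_i$ with $\Delta_i\eta^{-O(1)}$ colors.

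*Proof.* Write $\Delta_i=L_1\cdots L_r$, where $r=O(1)$ is the same for all $i$ and each $L_j\le\sqrt S$ is a power of two. Let $Q$ be the least power of two with $Q\ge2r/\eta$. We make $r$ passes. Before pass $j$, each color class has degree at most $L_j\cdots L_r$.

In pass $j$, split the edges of each class at each vertex into at most $L_{j+1}\cdots L_r$ blocks of size at most $L_j$. Refine the colors by a pairwise independent hash with $QL_j$ values. Discard an edge if it collides with another edge in one of its two blocks. This restores the degree invariant.

Count each edge once for each block in which it collides. This count is a sum over blocks, and its expectation is at most $2/Q$ per edge. Fix the hash by conditional expectations. In total we discard at most a $2r/Q$ fraction of the edges and use $\Delta_iQ^r$ colors. ∎

**Lemma 3 (constant-factor rounding).** Let $x$ be a fractional matching whose nonzero weights are at least $n^{-O(1)}$, and let $c_e\in\{1,\dots,n\}$. In $O(1)$ rounds we can find a matching $M$ with $\sum_{e\in M}c_e=\Omega(\sum_e c_ex_e)$.

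*Proof.* Round the weights down to powers of two. Let $\lambda$ run through $O(1)$ increasing powers of two, from the least nonzero weight up to 1, with consecutive ratios at most $\sqrt S$. For each $\lambda$ do the following.

Call $e$ *light* if $0<x_e<\lambda$. At each vertex, sort the light edges by decreasing weight. Cut them into blocks of weight exactly $\lambda$, except that the last block may be lighter. Each block has at most $\sqrt S$ edges.

Mark the light edges pairwise independently, with probabilities $x_e/(4\lambda)$ and indicators $I_e$. A light edge gets weight $\lambda$ if it is the only marked edge in both its blocks, and weight 0 otherwise. Each new load is at most the old load rounded up to a multiple of $\lambda$, and hence at most 1.

The new contribution of the light edges to $\sum_e c_ex_e$ is at least
$$\lambda\sum_{e\text{ light}} c_eI_e\Big(1-\sum_{\text{blocks }b\ni e}\ \sum_{e'\in b\setminus\{e\}}I_{e'}\Big).$$
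The expectation of this expression is at least $1/8$ of their old contribution. Fix the marks by conditional expectations. After the pass with $\lambda=1$, the weights form a matching. ∎

**Basic step.** Apply Lemma 3 with $c_{uv}=\max(\deg u,\deg v)$ and $x_e=1/c_e$. Deleting $V(M)$ removes at least $\frac12\sum_{e\in M}c_e$ edges, which is a constant fraction of all edges.

## 3. Samples that can be enumerated

An *instance* $(F,\Delta,N)$ is a graph $F$ of maximum degree at most $\Delta$ with a vertex cover of size at most $N$. Here $\Delta$ is a power of two, and $N$ is used only in the analysis. Let $w_e=1/\Delta$ on $F$, so that $|w|\le N$.

A *test* is a function $f(v,u)\in[0,1]$ on ordered adjacent pairs. For random weights $\hat w$ on $F$, let
$$\operatorname{err}_v(f)=\Big|\sum_u(\hat w_{uv}-w_{uv})f(v,u)\Big|.$$
We call $\hat w$ a *sample* of the instance if:

* **(S1)** its loads are at most 4, its support has maximum degree at most $2D$, and $\mathbb E\hat w\le w$;
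* **(S2)** $\mathbb E\sum_v\operatorname{err}_v(f)^2=O(N/A)$ for every fixed test $f$.

Each sample below is determined by a uniform seed from a set of size $n^{O(1)}$. The algorithm stores the nonzero weights for *all* seeds, so probabilities are just averages over a list.

**Pruning rule.** Suppose $\tilde w$ satisfies (S2), $\hat w\le\tilde w$ has loads at most 4, and $\mathbb E(|\tilde w|-|\hat w|)=O(N/A)$. Then $\hat w$ satisfies (S2).

Indeed, the error of $\hat w$ at $v$ is at most 4, and it exceeds that of $\tilde w$ by at most $\tilde w(v)-\hat w(v)$. So its square is at most twice the squared error of $\tilde w$, plus $8(\tilde w(v)-\hat w(v))$.

**Lemma 4.** Let a graph be properly edge-colored with $k$ colors, where $k$ is a power of four. Let $\Delta$ be a power of two with $D\le\Delta\le k$, and put $\kappa=kD/\Delta$. There are random weights $\tilde w_e$, all multiples of $1/D$, such that for every vertex $v$ and all reals $f_u$,
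$$\mathbb E\tilde w_e=\frac1\Delta,\qquad \operatorname{Var}\Big(\sum_u\tilde w_{uv}f_u\Big)\le\frac{2}{D\Delta}\sum_uf_u^2. \tag{1}$$
There are $k\kappa^{O(1)}$ seeds. Each edge has nonzero weight for only $\kappa^{O(1)}$ seeds, which can be listed from its color.

*Proof.* Identify the colors with the vertices of the expander on $\mathbb Z_{\sqrt k}^2$. Take its $h$-th power, for the least $h$ with $(25/32)^h\le1/\kappa$. This power has degree $d=8^h\in[\kappa,\kappa^{O(1)}]$ and is given by permutations $\Gamma_1,\dots,\Gamma_d$. Its nontrivial normalized eigenvalues have square at most $1/\kappa$.

Choose a uniform color $y$. Independently, choose pairwise independent bits $I_1,\dots,I_d$ of mean $\kappa/d$, from a space of size $d^2$. An edge of color $c$ gets weight $D^{-1}\sum_iI_i\mathbf 1[\Gamma_i(y)=c]$. This has mean $\kappa/(kD)=1/\Delta$, and it is nonzero for at most $d^3$ seeds.

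The edges at $v$ have distinct colors, so we may regard $f$ as a function on colors, extended by zero. Let $Z=\sum_iI_if(\Gamma_i(y))$. Pairwise independence gives $\mathbb E\operatorname{Var}(Z\mid y)\le\kappa\|f\|_2^2/k$. The eigenvalue bound gives $\operatorname{Var}\mathbb E(Z\mid y)\le\kappa^2\cdot\kappa^{-1}\|f\|_2^2/k$. Add these and divide by $D^2$. ∎

The next lemma builds a sample while the graph is still shrinking. Its neighborhoods are then ready as soon as the final graph is known.

**Lemma 5 (pipelined sampling).** Let $R=2^J$, and assume $B^{CR}\le S$ for a large constant $C$. Let graphs $F_J\supseteq\dots\supseteq F_0$ be revealed in this order. Suppose that:

* $F_j$ has maximum degree at most $\Delta B^j$;
* $F_J$ comes properly edge-colored with $\Delta B^{O(J+1)}$ colors;
* $(F_0,\Delta,N)$ is an instance, and $N\ge\sum_j|F_j|/(\Delta B^{2j})$.

Using $O(1)$ rounds after each revelation and $|F_J|B^{O(R)}$ memory, we can list a sample $\hat w$ of $(F_0,\Delta,N)$, together with all nonempty radius-$R$ balls of each support.

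If $\Delta<D$, then $\hat w=w$. If $\Delta\ge D$, then its loads are at most 2 and its nonzero weights lie in $[1/D,A/D]$.

*Proof.* First let $\Delta\ge D$. Apply Lemma 4 to $F_J$, adding unused colors as needed. Each edge is copied $B^{O(J+1)}$ times.

For each seed, when $F_j$ is revealed, *prune* every vertex whose $\tilde w$-load in $F_j$ exceeds $2B^{2j}$. Let $H_j$ consist of the edges of $F_j$ that have positive weight and no endpoint pruned so far. Its maximum degree is at most $2DB^{2j}$. Let $\hat w$ be $\tilde w$ restricted to the edges of $H_0$ of weight at most $A/D$.

By (1), the restriction of $\tilde w$ to $F_0$ satisfies (S2). By (1) and (F2), pruning at time $j$ loses expected weight at most $8|F_j|/(D\Delta B^{2j})$. These losses sum to at most $8N/D$. The weight cap loses at most $(D/A)\mathbb E\tilde w_e^2\le3/(A\Delta)$ per edge, and so at most $3N/A$ in total. By the pruning rule, $\hat w$ is a sample.

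If $\Delta<D$, take $H_j=F_j$ and $\hat w=w$.

In both cases we maintain the radius-$R/2^j$ balls of $H_j$, starting with radius 1 at $j=J$. When $F_j$ is revealed, we delete the edges outside $H_j$ from the stored balls. We then double the radius: each vertex fetches the balls of the vertices in its own ball. Since $H_j$ has degree $B^{O(j+1)}$, the data per vertex has size $B^{O((j+1)R/2^j)}=B^{O(R)}$. Finally we restrict the balls to the support of $\hat w$. ∎

## 4. A stable fractional process

Fix $\theta\in\{0,1\}$, $\gamma\in(0,1)$, $L\ge1$, and an $L$-Lipschitz function $\varphi:[0,1]\to(0,1]$ with $\varphi(0)=1$. Start with $r_v=1$ for all $v$. One step on weights $w$ computes
$$a(v,u)=r_v^\theta r_u,\qquad d_v=\sum_uw_{uv}a(v,u),\qquad K_{uv}=d_u+d_v+\gamma,\qquad s_v=\sum_u\frac{w_{uv}a(v,u)}{K_{uv}},$$
and replaces each $r_v$ by $r_v\varphi(s_v)$.

We also put $z_{uv}=w_{uv}r_ur_v/K_{uv}$ and $\Phi=\sum_{uv}w_{uv}r_ur_v$. Note that
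$$d_v\le w(v),\qquad s_v\le\min(1,d_v/\gamma),\qquad z(v)=r_v^{1-\theta}s_v .$$
A run of $T$ steps has locality $O(T)$. Hats denote the same process run on a sample $\hat w$.

**Lemma 6 (stability).** After $T$ steps, let $\rho=\min_vr_v$ and $\bar r_v=\mathbb E\hat r_v$. Then
$$\sum_{uv}w_{uv}\bar r_u\bar r_v\le\Phi+O\Big(\frac{(8L)^TN}{\rho\gamma\sqrt A}\Big).$$

*Proof.* Let $r_v^+$ and $r_v^-$ be the larger and smaller of $r_v$ and $\hat r_v$, and let $\xi_v=r_v^+-r_v^-$. We track the following sum over ordered pairs, which is initially zero:
$$\mathcal E=\sum_{(v,u)}\hat w_{uv}\,r_u^+\,\xi_v .$$

Write "noise" for any nonnegative quantity of expectation $O(N/(\gamma\sqrt A))$. The load bounds and the vertex cover give $\sum_v(w(v)+\hat w(v))^2=O(N)$. By (S2) and Cauchy–Schwarz,
$$\sum_v\operatorname{err}_v(f)\,\frac{w(v)+\hat w(v)}{\gamma}$$
is noise for every fixed test $f$. All tests below come from the run on $w$, so they are fixed.

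Consider one step, and let $\epsilon_v=|s_v-\hat s_v|$. Then $\epsilon_v\le\min\{1,(w(v)+\hat w(v))/\gamma\}$. The step does not increase $r_v^+$, and it increases $\xi_v$ by at most $Lr_v^-\epsilon_v$. So it increases $\mathcal E$ by at most $L$ times
$$\begin{aligned}\sum_vr_v^-\epsilon_v\sum_u\hat w_{uv}r_u^+&\le\sum_vr_v^-\epsilon_v\Big(\sum_u\hat w_{uv}\xi_u+\operatorname{err}_v(f_0)+\sum_uw_{uv}r_u\Big)\\&\le\mathcal E+\text{noise}+\sum_vc_vd_v\epsilon_v .\end{aligned}\tag{2}$$
Here $f_0(v,u)=r_u$ and $c_v=\hat r_v^{1-\theta}$, and we used $r_v^-\le c_vr_v^\theta$.

Let $G_v=\sum_u\hat w_{uv}|a(v,u)-\hat a(v,u)|$ and $\zeta_v=|d_v-\hat d_v|$. Then $\zeta_v\le G_v+\operatorname{err}_v(a)$. For either value of $\theta$,
$$c_v|a(v,u)-\hat a(v,u)|\le r_u^+\xi_v+r_v^+\xi_u ,$$
so $\sum_vc_vG_v\le2\mathcal E$.

Now use the identity $\frac aK-\frac{\hat a}{\hat K}=\frac{a-\hat a}K+\frac{\hat a(\hat K-K)}{K\hat K}$ and the bound $d_v\le K_{uv}$. They give
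$$d_v\epsilon_v\le\frac{w(v)}\gamma\operatorname{err}_v\Big(\frac{\gamma a}K\Big)+G_v+\sum_u\hat w_{uv}\hat a(v,u)\frac{\zeta_u+\zeta_v}{\hat K_{uv}} .$$
Multiply by $c_v\le 1$ and sum over $v$. Since $c_v\hat a(v,u)=\hat r_u\hat r_v$ is symmetric, the last term sums to $2\sum_vc_v\hat s_v\zeta_v$. As $\hat s_v\le\min(1,\hat w(v)/\gamma)$, this is at most $2\sum_vc_vG_v+\text{noise}$. Hence
$$\sum_vc_vd_v\epsilon_v\le6\mathcal E+\text{noise}.$$

By (2), one step takes $\mathcal E$ to at most $8L\mathcal E+L\cdot\text{noise}$. After $T$ steps, $\mathcal E\le(8L)^T\cdot\text{noise}$.

At that point $\mathcal E\ge\rho\sum_v\hat w(v)\xi_v$, and $(\hat r_v-r_v)_+\le1-r_v\le LTw(v)/\gamma$. Therefore
$$\sum_vw(v)(\hat r_v-r_v)_+\le\frac{\mathcal E}\rho+LT\sum_v\operatorname{err}_v(1)\frac{w(v)}\gamma\le\frac{(8L)^T}{\rho}\cdot\text{noise}.$$
To finish, take expectations and use $\bar r_u\bar r_v\le r_ur_v+(\bar r_u-r_u)_++(\bar r_v-r_v)_+$. ∎

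### Process I, for maximal matching

Take $\theta=0$, $\varphi(s)=1-s/2$, $L=1$, $\gamma=B^{-6}$ and $T=15t$. Output $x=\frac12\sum_{\text{steps}}z$.

Then $x(v)=1-r_v$, so $x$ is a fractional matching and $|x|\le N$. The same holds for $\hat x$. Also $\rho\ge2^{-T}$ and $\hat x_e\le T\hat w_e/\gamma\le B^7\hat w_e$.

One step lowers $\Phi$ by at least
$$\frac14\sum_{uv}w_{uv}r_ur_v(s_u+s_v)=\frac14\sum_vd_vz(v)=\frac14\sum_ez_e(K_e-\gamma)=\frac14(\Phi-\gamma|z|).$$
So at the end $\Phi\le(3/4)^TN+\gamma N=O(N/B^6)$. The error term in Lemma 6 is $O(B^{60+6-75}N)$. Hence
$$\sum_{uv}w_{uv}\bar r_u\bar r_v=O(N/B^6).\tag{3}$$

### Process II, for approximate matching

Take $\theta=1$, $L=4t$, $\varphi(s)=2^{-Ls}$, $\gamma=2^{-L}=B^{-4}$ and $T=\lceil L/\log(L/2)\rceil=O(t/\log t)$. Output $x=\sum_{\text{steps}}z$, so that $r_v=2^{-Lx(v)}$.

In either run, a step adds at most 1 to $x(v)$. Once $x(v)\ge2$, it adds at most $4r_v/\gamma\le4\gamma$. So all output loads are at most 4, and $\rho\ge B^{-16}$.

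We have $\sum_vd_v=2\Phi$ and $s2^{-Ls}\le1/L$. So the value of $\Phi$ after a step is
$$\sum_{uv}z_{uv}(d_u+d_v+\gamma)\varphi(s_u)\varphi(s_v)\le\sum_vd_vs_v\varphi(s_v)+\gamma|z|\le\frac2L\Phi+\gamma|z| .$$
At the end, $\Phi\le(2/L)^TN+4\gamma N\le5\gamma N$.

For large $t$ we have $(8L)^T=2^{(1+o(1))L}\le B^5$. Lemma 6 therefore gives $\sum_{uv} w_{uv}\bar r_u\bar r_v=O(N/B^4)$.

Let $\bar x=\mathbb E\hat x$. By Jensen's inequality, $\bar x(v)\le1/4$ implies $\bar r_v\ge1/B$. Also $\hat x_e\le T\hat w_e/\gamma$. We conclude that
$$\bar x(v)\le4,\qquad\bar x_e\le\frac{B^5}\Delta,\qquad\#\{uv\in F:\bar x(u),\bar x(v)\le\tfrac14\}=O\Big(\frac{\Delta N}{B^2}\Big).\tag{4}$$

**Precision.** A step of either process is $B^{O(1)}$-Lipschitz in the maximum norm. So $O(t^2)$-bit arithmetic computes each $\hat x_e$ from below, as a nonnegative multiple of $D^{-3}$, with error at most $D^{-2}$. This changes each load by at most $2/D$ and the total weight by at most $2N/D$.

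## 5. Rounding almost without loss

**Lemma 7.** Let $H$ have maximum degree at most $2D$ and a vertex cover of size at most $N$. Let $x$ be a fractional matching on $H$ with $\|x\|_\infty\le B^{-35}$. There is an algorithm with locality $O(t)$ and a shared seed of $O(t^2)$ bits that outputs a matching $M$ with
$$\Pr[e\in M]\le x_e\ \text{ for all } e,\qquad\mathbb E|M|\ge|x|-O(N/B^6).\tag{5}$$

*Proof.* Let $q=B^{14}$. Compute short names, and label each edge by the unordered pair of its endpoints' names. Adjacent edges get different labels. Regard the labels as elements of a field of size $P=B^{O(1)}$, where $P\ge2Dq$ is a power of two.

We describe one step, assuming $\|x\|_\infty\le q^{-2}$. It produces a matching $M'$ and a fractional matching $x'$ on the unmatched vertices.

*Choosing the matching.* Draw a partition $g$ into $q$ parts as in (F5), and let $y=\operatorname{trim}(x^g)$. By (F3)–(F5), $\mathbb E|y|\ge(1-4/\sqrt q)|x|$. Put $\pi_e=\lfloor Py_e/4\rfloor/P$.

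For a pair $\sigma=(\sigma',\sigma'')$ of field elements, mark $e$ if $\sigma'\cdot\mathrm{label}(e)+\sigma''$ is among the first $P\pi_e$ field elements. By (F1), $e$ is an isolated marked edge for at least $P^2\pi_e/2$ pairs $\sigma$. Put $e$ in $M_\sigma$ for exactly the first $P^2\pi_e/2$ of these. Each $M_\sigma$ is a matching whose edges lie inside parts.

Draw pairwise independent uniform pairs $\sigma_1,\dots,\sigma_q$, and let $M'$ agree with $M_{\sigma_i}$ on part $i$. Then $\Pr[e\in M'\mid g]=\pi_e/2$. Since $|H|\le2DN$, it follows that
$$\Pr[e\in M']\le x_e/8,\qquad\mathbb E|M'|\ge|x|/8-O(N/\sqrt q).\tag{6}$$

*Updating the weights.* Let $I_v$ indicate that $v$ is unmatched, and let $p_v=\mathbb E[I_v\mid g]=1-\pi(v)/2\ge7/8$. Given $g$, any two indicators in different parts are independent. Define
$$x''_{uv}=\frac78\,x_{uv}\,\mathbf 1[g(u)\ne g(v)]\,\frac{I_uI_v}{p_up_v},\qquad x'=\operatorname{trim}(x'').$$
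Then $\mathbb Ex''=\frac78(1-1/q)x$ and $x'\le\frac87x$.

Moreover $x''(v)\le Y_v:=\sum_ux_{uv}I_u/p_u$, and $\mathbb E[Y_v\mid g]=x(v)$. Each $I_u/p_u$ has conditional variance at most $1/7$. Hence
$$\operatorname{Var}Y_v\le\frac17\sum_{u,u'}x_{uv}x_{u'v}\Pr[g(u)=g(u')]\le\frac17\Big(\frac{x(v)}{q^2}+\frac{x(v)^2}q\Big)\le\frac{x(v)}q .$$
By (F3) and (F4),
$$\mathbb Ex'_e\le\tfrac78x_e,\qquad\mathbb E|x'|\ge\tfrac78|x|-O(N/\sqrt q).\tag{7}$$

*Iterating.* Perform $32t$ steps with fresh seeds, and let $M$ be the union of the matchings. The weights stay below $(8/7)^{32t}B^{-35}\le q^{-2}$, as required.

Summing (6) and (7) over the steps gives $\Pr[e\in M]\le x_e$ and
$$\mathbb E|M|\ge|x|-(7/8)^{32t}N-O(tN/B^7).$$
This implies (5). Each step has locality $O(1)$ and uses $O(t)$ random bits. ∎

Each step multiplies the bit lengths of the weights by at most $B^{O(1)}$. So exact rational arithmetic needs only $B^{O(t)}$ space per ball.

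We now choose one good matching from a list, without testing each one against all of $F$. A matching *leaves* an edge if it covers neither endpoint.

**Lemma 8 (selection).** Run Process I on a sample of $(F,\Delta,N)$. Suppose each outcome $\hat x$ is rounded to a random matching satisfying (5), and that the matchings for all seeds are listed. In $O(1)$ rounds, with memory linear in the list, we can select one that leaves $O(\Delta N/B^2)$ edges of $F$.

*Proof.* Let $p_v$ be the fraction of the listed matchings that miss $v$. Since $\hat x(v)=1-\hat r_v$, (5) gives $p_v\ge\bar r_v$ and $\sum_v(p_v-\bar r_v)=O(N/B^6)$. Together with (3), this gives
$$\sum_{uv}w_{uv}p_up_v=O(N/B^6).$$

Compute $X=\{v:p_v\le B^{-2}\}$. Only $O(\Delta N/B^2)$ edges have no endpoint in $X$. Every matching covers at most $2N$ vertices, so $|X|\le4N$.

Select the matching that covers the most vertices of $X$. It misses at most $4N/B^2$ of them, and each has degree at most $\Delta$. ∎

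## 6. Removing edges with sublinear memory

A *reduction* chooses a matching $M$ in the current graph and deletes a vertex set $Z\supseteq V(M)$. It is *exact* if $Z=V(M)$. It is *approximate* if $|Z|\le c|M|$ for a fixed large constant $c$. Reductions of each kind compose, and exact reductions are also approximate. From now on, $m$ is the current number of edges.

Suppose the vertices have *budgets* $b_v\ge\deg v$ that are powers of $B$. Put
$$\Psi=\sum_vb_v,\qquad b_{uv}=\max(b_u,b_v).$$
*Class $\Delta$* consists of the edges with $b_e=\Delta$. It has maximum degree at most $\Delta$ and is covered by $U_\Delta=\{v:b_v=\Delta\}$. The *parity* of class $B^i$ is the parity of $i$.

The *initial budgets* give each non-isolated vertex the least power of $B$ that is at least its degree. They satisfy $\Psi\le2Bm$.

**Lemma 9 (merging).** Let $M_\Delta$ be a matching in class $\Delta$, for each class of one parity. In $O(1)$ rounds we can find a matching $M$ that leaves at most $8\Psi/B^2$ more edges in these classes than the $M_\Delta$ leave in their own classes.

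*Proof.* Drop each edge of $M_\Delta$ that meets an edge of some $M_{\Delta'}$ with $\Delta'>\Delta$. Dropping it exposes at most $2\Delta$ edges of class $\Delta$, which we charge to the higher edge.

An edge of $M_{\Delta'}$ meets at most two edges of each lower matching. So its charge is at most $\sum_{\Delta\le\Delta'/B^2}4\Delta\le8\Delta'/B^2$. Finally, $|M_{\Delta'}|\le|U_{\Delta'}|$. ∎

Let $R(t)=t$ for exact reductions and $R(t)=t/\log t$ for approximate ones.

**Proposition 10.** There is a constant $C$ with the following property. If $B^{CR(t)}\le S$, then for any integer $h\ge1$ we can find a reduction that leaves at most $m/B^h$ edges. It takes $O(h+\log t)$ rounds and $O(n+mB^{CR(t)})$ total memory.

*Proof.* Start with the initial budgets and work in stages. After each stage, divide $b_v$ by $B$ if $\deg v\le b_v/B$. Deleted vertices have degree zero, and budgets may fall below 1.

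We show that a stage takes $O(1)$ rounds and leaves $O(\Psi/B^2)$ edges. Each new budget is at most $b_v/B+B\deg v$, so the new value of $\Psi$ is then $O(\Psi/B)\le\Psi/\sqrt B$. Hence $2h+4$ stages suffice.

*Preparing a stage.* Choose $J$ so that $2^J=\Theta(R(t))$ exceeds the locality of the algorithms used below. Insert $J$ idle stages at the start, in which the graph and budgets do not change.

For each real stage $\tau$ and each power $\Delta\geq1$ of $B$, define the following graphs.

* For $1\le j\le J$, the graph $F_j$ consists of the edges that are present at the start of stage $\tau-j$ and satisfy $\Delta\le b_e\le\Delta B^j$ at that time.
* The graph $F_0$ is class $\Delta$ at the moment it is processed in stage $\tau$.

Budgets never increase, and they fall by a factor of at most $B$ per stage. So these graphs are nested, and $F_j$ has maximum degree at most $\Delta B^j$.

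Let $\Psi$ and $U_\Delta$ refer to stage $\tau$. At stage $\tau-j$ there are at most $B^j\Psi$ edges, and each lies in $F_j$ for at most $j+1$ values of $\Delta$. Therefore
$$N_\Delta:=|U_\Delta|+\sum_{j=0}^J\frac{|F_j|}{\Delta B^{2j}}\qquad\text{satisfies}\qquad\sum_\Delta\Delta N_\Delta=O(\Psi).\tag{8}$$

At stage $\tau-J$, color the graphs $F_J$ by Lemma 2 with $\eta=B^{-2J-2}$. At most $\Psi/B^2$ edges are discarded. We omit them from the corresponding graphs $F_j$ and count them as left by stage $\tau$.

Then run Lemma 5 during stages $\tau-J,\dots,\tau$. The graphs $F_j$ are determined by the deterministic execution, so they are the same for every seed in the list.

At any time, $O(J)$ stages are being prepared in parallel. This takes $O(1)$ rounds per stage and $mB^{O(R(t))}$ memory. When a class is processed, we already hold its sample and all the balls needed to run local algorithms on it.

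*An exact stage.* Process the even classes, and then the odd ones.

For $\Delta\ge D$, run Process I on the sample. Since $\hat x_e\le B^7A/D\le B^{-35}$, we can apply Lemma 7. We do so for all $B^{O(t)}$ seeds; the precision loss is absorbed in (5). Lemma 8 then selects a matching that leaves $O(\Delta N_\Delta/B^2)$ edges.

For $\Delta<D$, we hold the balls of $F_0$ itself. Repeat the following step $O(t)$ times.

1. Let $c_{uv}$ be the larger current degree of $u$ and $v$ in $F_0$.
2. Mark $e$ with probability $2^{-\lceil\log(4c_e)\rceil}$, using a pairwise independent hash of its short label.
3. Match the isolated marked edges and delete their endpoints.

By (F1), a step removes at least a $1/32$ fraction of the edges in expectation. The whole seed has $O(t^2)$ bits. Try all seeds and take the best one, which leaves at most $|F_0|/B^2\le\Delta N_\Delta/B^2$ edges.

After each parity, merge the matchings by Lemma 9 and delete the matched vertices. By (8), $O(\Psi/B^2)$ edges remain.

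*An approximate stage.* Run Process II on all classes. Let $\bar x$ be the sum, over classes, of the averaged outputs. A vertex $v$ has degree at most $b_v$ and meets only classes $\Delta\ge b_v$. So (4) gives
$$\bar x(v)\le\sum_{i\ge0}\min(4,B^{5-i})=O(1).$$

Let $X$ be the set of vertices whose computed load is at least $1/5$. Outside $X$, the exact load in each class is at most $1/4$. By (4) and (8), only $O(\Psi/B^2)$ edges avoid $X$.

Scale the computed weights down by a constant and apply Lemma 3 with $c_e=1$. This gives a matching $M$ with $|M|=\Omega(|X|)$. Delete $X\cup V(M)$. ∎

**Proposition 11.** Let $\log n\le f\le n^{O(1)}$. With total memory $O(m+n)$, we can leave at most $m/f$ edges by

* an exact reduction in $O(\sqrt{\log f})$ rounds, or
* an approximate reduction in $O(\sqrt{\log f/\log\log f})$ rounds.

*Proof.* Let $m_0$ be the starting number of edges. Put $k(t)=tR(t)$, so that $k(2t)\le4k(t)$, and let $t_0=\lceil\log\log\log n\rceil$. First use $O(t_0^2)$ basic steps to reach $m\le m_0/2^{Ck(t_0)}$. Since $f\ge\log n$, this cost is within both bounds.

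Now take $t=t_0,2t_0,4t_0,\dots$, as long as $k(t)\le\min(\log f,(\log S)/C)$. On reaching $t$ we have $m\le m_0/2^{Ck(t)}$, so Proposition 10 uses memory $O(m_0+n)$. Apply it with $h=\lceil3CR(t)\rceil$. This takes $O(R(t))$ rounds and establishes the invariant for $2t$.

The last value $t_*$ satisfies $k(t_*)=\Theta(\log f)$. One more application at $t_*$, with $h=O(R(t_*))$, leaves at most $m_0/f$ edges. The costs grow geometrically and sum to $O(R(t_*))$, which is the claimed bound in each case. ∎

## 7. Removing edges with near-linear memory

When $B$ exceeds $n/S$, vertex partitioning can replace the collection of balls. The memory overhead is then only polynomial in $B$.

**Proposition 12.** There is a constant $C'$ with the following property. If $B\ge(n/S)\log n$ and $B^{C'}\le\min(S,m/n)$, then we can find an exact reduction that leaves $O(m/B)$ edges. It takes $O(1)$ rounds and $O(mB^{C'})$ total memory.

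*Proof.* Use the initial budgets. The classes with $\Delta<D$ contain at most $nD\le m/B$ edges in total, so we ignore them. Process the other classes one parity at a time.

Color them by Lemma 2 with $\eta=B^{-2}$, and count the discarded edges as left. For each class $F$, put $N=2|U_\Delta|$ and apply Lemma 5 with $J=2$ and all $F_j=F$. We obtain a sample $\hat w$ with loads at most 2 and nonzero weights in $[1/D,A/D]$.

*Partitioning.* Let $q=A^6$. In each support, compute short names and append $v\bmod q$ to the name of $v$. There are still $B^{O(1)}$ names, and each belongs to at most $2n/q$ vertices. Enumerate the $B^{O(1)}$ partitions $g$ of (F5).

The nonzero weights of $\hat w^g$ lie in $[A^{-2},A^{-1}]$. By (F5), partitioning adds at most $\sum_v\hat w(v)/A=O(N/A)$ to the total mean squared error. So $\hat w^g$ satisfies (S2).

Next, prune $\hat w^g$ in two ways.

* Remove the vertices of load greater than 4. By (F2) and (F5), the expected weight lost is $O(N/A)$.
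* Remove the parts with more than $5An/q$ vertices. For an edge $uv$, conditioned on $g(u)=g(v)$, its part has expected size at most $5n/q$ by 3-wise independence. By Markov's inequality, the expected weight lost is again $O(N/A)$.

By the pruning rule, the result is a sample. Its support has maximum degree at most $4A^2$ and splits into disjoint parts with at most $5n/A^5$ vertices each.

*Solving the parts.* Each part fits on one machine. Run Process I there, obtaining weights $x_e\le B^7/A=B^{-143}$.

Let $P=A^3$, and replace each edge $e$ by $\lfloor Px_e\rfloor$ parallel copies. The resulting multigraph on a part has at most $5n/A^2\le S$ edges. By Vizing's theorem, we can edge-color it with $P(1+B^{-143})$ colors.

Choose a uniform color, the same in all parts. This gives a matching $M$ with $\Pr[e\in M]\le x_e$ and
$$\mathbb E|M|\ge\frac{|x|-4A^2N/P}{1+B^{-143}}\ge|x|-O(N/B^6).$$
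So (5) holds, and Lemma 8 selects a matching that leaves $O(\Delta|U_\Delta|/B^2)$ edges of the class.

Merge the classes by Lemma 9 and delete the matched vertices. After both parities, $O(m/B+\Psi/B^2)=O(m/B)$ edges remain. Each edge was copied $B^{O(1)}$ times, which gives the memory bound. ∎

## 8. Proof of Theorem 1

Let $m_0$ be the number of input edges, and put $f=(2(n/S)\log n)^{C'}$. Then $\log f=\Theta(\ell+\log\log n)$.

If $f>S$, then $\log f=\Theta(\log n)$. Proposition 11 with factor $n^2$ removes all edges within the claimed number of rounds. Otherwise, proceed as follows.

1. Use Proposition 11 to reach $m\le m_0/f$.
2. While $m\ge nf$, let $y=\min(m_0/m,\ m/n,\ S)$. Apply Proposition 12 with the largest power of two $B$ such that $B^{C'}\le y$.
3. Use Proposition 11 with factor $f^2$ to reach $m\le S$. Finish with a greedy maximal matching on one machine.

In step 2 we always have $y\ge f$, so $B\ge(n/S)\log n$. The memory used is $O(m_0)$. Each iteration divides $m$ by $\Omega(B)$, which is at least $y^{1/(2C')}$ for large $n$. There are three cases.

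* If $y=m_0/m$, then $\log(m_0/m)$ grows by a factor of at least $1+1/(2C')$.
* If $y=m/n$, then $\log(m/n)$ falls to at most $1-1/(2C')$ times its value.
* The case $y=S$ occurs $O(1)$ times.

So step 2 takes $O(\log\log n)$ rounds. Steps 1 and 3 take $O(\sqrt{\log f})$ rounds with exact reductions, and $O(\sqrt{\log f/\log\log f})$ rounds with approximate ones.

**Part (a).** With exact reductions, only matched vertices are deleted and no edge remains. So the union of the matchings is a maximal matching.

**Part (b).** With approximate reductions, the deleted vertices form a vertex cover of size $O(|M|)$, where $M$ is the union of the matchings. Hence both are $O(1)$-approximations.

Let $\nu$ denote the matching number, and let $G$ be the input graph. Since $\nu(G-V(M))\le\nu(G)-|M|$, each repetition on the unmatched vertices lowers their matching number by a constant factor. After $O(\log(1/\varepsilon'))$ repetitions it is at most $\varepsilon'\nu(G)$.

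The accumulated matching $M$ then satisfies $\nu(G)\le2|M|+\varepsilon'\nu(G)$. Adding an $O(1)$-approximate cover of $G-V(M)$ to $V(M)$ gives a vertex cover of size at most $2|M|+O(\varepsilon')\nu(G)$. Take $\varepsilon'$ to be a small constant multiple of $\varepsilon$.

**Larger total memory.** Suppose the total memory is $O((m_0+n)n^\beta)$. If $f>\min(S,n^\beta)$, then $\ell=\Theta(\log n)$ and the bounds already proved suffice.

Otherwise, skip step 1 and replace $m_0$ by $m_0n^\beta$ in step 2. In step 3, apply Proposition 10 directly, with the largest $t$ such that $B^{CR(t)}\le\min(S,n^\beta)$. This gives $t=\Theta(\sqrt{\log n})$ for exact reductions and $t=\Theta(\sqrt{\log n\log\log n})$ for approximate ones. Step 3 then takes $O((\log f)/t+\log\log n)$ rounds, as claimed. ∎
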